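\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]

\begin{document}

\title{On codegrees, blow-ups and Sidorenko's inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give local conditions on the codegrees of a bipartite graph which imply that it is Sidorenko and forcing. They put no restriction on the size or the global structure of the graph. As a consequence, the number of copies in the one-sided blow-up theorem of Conlon and Lee drops from $|A|!$ to $O(\Delta^2)$, where $\Delta$ is the maximum degree. If the degrees on one side are at most $r$, then an ordinary blow-up of order $O(r\log\Delta)$ is enough. We also show that Sidorenko's inequality holds for every bipartite graph up to an error which vanishes for quasirandom graphs.
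\end{abstract}

\section{Introduction}

A {\it graphon} is a symmetric measurable function $W:[0,1]^2\to[0,1]$. The density of a graph $H$ in $W$ is
$$t(H,W)=\int\prod_{uv\in E(H)}W(x_u,x_v)\prod_{v\in V(H)}dx_v .$$
We write $d=\int W$ and always assume that $d>0$. Let $v(H)$ and $e(H)$ be the numbers of vertices and edges of $H$, and put
$$\tau(H)=t(H,W)\,d^{-e(H)}.$$
The graph $H$ is {\it Sidorenko} if $\tau(H)\geq 1$ for every $W$. It is {\it forcing} if $\tau(H)=1$ holds only when $W$ is constant almost everywhere.

Erd\H{o}s and Simonovits, and Sidorenko \cite{Sid}, conjectured that all bipartite graphs are Sidorenko. The forcing conjecture added that those containing a cycle are forcing. Both statements were recently disproved by a graph on $35$ vertices in which the degrees on one side are equal to three \cite{OAI}. The problem is now to understand which graphs have these properties.

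Most known examples have a special global structure. Conlon, Fox and Sudakov \cite{CFS} treated graphs in which some vertex is joined to the whole opposite class. Li and Szegedy \cite{LS} introduced the logarithmic calculus, showed that such graphs are forcing unless they are trees, and found gluing operations which preserve the Sidorenko property. In the language of entropy (see also \cite{KR}) their method led to large recursively defined families \cite{Sz,CKLL}. Other examples come from graph norms \cite{Hat}.

The result closest to ours is due to Conlon and Lee \cite{CL}. Let $H$ have vertex classes $A$ and $B$, and let $H_A^p$ be obtained by replacing each vertex of $B$ with $p$ copies. They proved that $H_A^p$ is Sidorenko for $p=|A|!$. Their method averages over all permutations of $A$. For this reason their conditions, and the later ones in \cite{Cor,ILL}, compare the number of vertices of degree $r$ in $B$ with $\binom{|A|}{r}$. Our first theorem needs only local information. The {\it codegree} of two vertices is the number of their common neighbours.

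\begin{theorem}\label{main}
Let $H$ be a bipartite graph with classes $A\neq\emptyset$ and $B$, and let $k\geq 1$ be an integer. Assume that each vertex of $A$ has at most $k$ vertices at distance two, and has codegree greater than $72k$ with at least one of them. Then $H$ is Sidorenko and forcing.
\end{theorem}

The codegree condition holds, for instance, if more than $72k^2$ paths of length two start at each vertex of $A$. No symmetry is assumed, and the vertices of $B$ may have pairwise different neighbourhoods. For blow-ups we immediately get a bound which does not depend on the number of vertices.

\begin{corollary}[One-sided blow-ups]\label{oneside}
Let $H$ be a connected bipartite graph with $|A|\geq 2$ and with maximum degrees $\Delta_A,\Delta_B$ in its two classes. Then $H_A^p$ is Sidorenko and forcing for every $p>72\Delta_A(\Delta_B-1)$.
\end{corollary}

At the price of a logarithm, the number $k$ may vary from place to place. This allows the degrees in $A$ to have many different orders of magnitude.

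\begin{theorem}\label{local}
Let $H$ be a bipartite graph whose class $A\neq\emptyset$ is partitioned into pairs. For a pair $v$ let $k(v)$ be one plus the number of other pairs at distance two from $v$. If every pair $v$ has codegree at least $1000\,k(v)\log_2(16k(v))$, then $H$ is Sidorenko and forcing.
\end{theorem}

Let $H[m]$ be the graph obtained by replacing every vertex of $H$ with $m$ copies.

\begin{corollary}[Blow-ups]\label{twoside}
Let $H$ be a bipartite graph with maximum degree $\Delta\geq 1$ in which all degrees in $B$ are at most $r$. Then $H[m]$ is Sidorenko and forcing for every $m\geq 1000\,r\log_2(16r\Delta)$.
\end{corollary}

Thus $m=O(\log\Delta)$ works for the $1$-subdivision of any graph and for the incidence graph of any triple system.

The method also limits how badly Sidorenko's inequality can fail. It follows from \cite{CFS} that $\tau(H)\geq d^{|A|}$. In the next theorem $d$ is replaced by a quantity which measures how far $W$ is from being constant.

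\begin{theorem}\label{approx}
Let $H$ be a bipartite graph and $W$ be a graphon.
\begin{enumerate}
\item[(i)] If each vertex of $A$ has at most $k$ vertices at distance two, then $\tau(H)\geq\tau(K_{2,s})^{-|A|/(s-2k)}$ for every integer $s>2k$.
\item[(ii)] If $H$ has maximum degree $\Delta\geq1$ and no four-cycle, then $\tau(H)\geq\tau(K_{2,2\Delta})^{-3e(H)}$.
\end{enumerate}
\end{theorem}

These results fall short of a characterization of Sidorenko graphs. They do not decide the case of $K_{5,5}\setminus C_{10}$, and we do not know whether an absolute constant suffices in the two corollaries.

\section{Basics of Forks and Stars}

We use the logarithmic calculus in its information theoretic form. A {\it point} is a random variable with values in $[0,1]$. If $\xi_1,\dots,\xi_n$ are tuples of points, then $T(\xi_1,\dots,\xi_n)$ denotes the relative entropy of their joint law with respect to the product of their laws. The mutual information is $I(\xi;\eta)=T(\xi,\eta)$. We use freely the chain rule and the non-negativity of conditional mutual information. In particular
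\begin{equation}\label{chain}
T(\xi_1,\dots,\xi_n)=\sum_{i=1}^n I(\xi_i;\xi_{<i}),
\end{equation}
where $\xi_{<i}=(\xi_1,\dots,\xi_{i-1})$. If the variables are collected into groups, then $T$ is equal to the value of $T$ between the groups plus its values inside the groups.

Fix $W$. We say that two points {\it form an edge} if their joint density is $W/d$. Each of them then has density $\pi(x)=d^{-1}\int W(x,y)\,dy$. Let $J$ be their mutual information and let $h=\int\pi\ln\pi$. Then $h\geq 0$, with equality only if $\pi=1$, and
$$\mathbb{E}\ln (W(x,y)/d)=J+2h\leq\ln(1/d).$$
Isolated vertices do not affect $\tau(H)$, so we assume from now on that $H$ has none. Then $\delta(H)=(2e(H)-v(H))h$ is non-negative. If $H$ contains a cycle, then $\delta(H)=0$ implies $h=0$.

\begin{lemma}\label{jensen}
Let $x=(x_v)_{v\in V(H)}$ be points such that $x_u$ and $x_v$ form an edge whenever $uv\in E(H)$. Then
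$$\ln\tau(H)\geq e(H)J-T(x)+\delta(H).$$
\end{lemma}

\begin{proof}
We may assume that $T(x)$ is finite. Then $x$ has a density $g$ and $\mathbb{E}\ln g(x)=T(x)+v(H)h$. By the concavity of the logarithm,
$$\ln\tau(H)\geq\ln\mathbb{E}\Bigl(g(x)^{-1}\prod_{uv\in E(H)}W(x_u,x_v)/d\Bigr)\geq e(H)(J+2h)-T(x)-v(H)h.\qedhere$$
\end{proof}

\begin{definition}[Fork]
A fork with centre $z$ and leaves $x,x'$ is a triple of points in which $z$ forms an edge with both $x$ and $x'$. Its gain and its cost are
$$\gamma=2J-I(z;x,x'),\qquad \iota=I(x;x').$$
For $s\geq1$ let $\Psi(s)$ be the supremum of $s\gamma-\iota$ over all forks.
\end{definition}

Every fork has $\gamma\leq J$. The {\it free fork}, whose leaves are conditionally independent given the centre, has $\gamma=\iota$. It follows that $0\leq\Psi(s)\leq sJ$ and that $\Psi$ is non-decreasing.

\begin{lemma}\label{psi}
We have $\Psi(s)\leq\ln\tau(K_{2,s})$. If $h=0$ and $\Psi(s)=0$ for some $s\geq 2$, then $W$ is constant.
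\end{lemma}

\begin{proof}
Take the leaves of a fork, together with $s$ copies of its centre which are conditionally independent given the leaves. For these points $T=\iota+s(2J-\gamma)$, so Lemma \ref{jensen} gives $\ln\tau(K_{2,s})\geq s\gamma-\iota$.

If $\Psi(s)=0$ with $s\geq2$, then the leaves of the free fork are independent. If also $\pi=1$, this says that $\int W(x,z)W(z,x')\,dz=d^2$ almost everywhere. The self-adjoint operator with kernel $W-d$ therefore has square zero, and so $W=d$.
\end{proof}

Call a fork {\it $s$-good} if $s\gamma-\iota\geq\Psi(s)/2$. Such forks exist (if $\Psi(s)=0$, take the free one), and they satisfy
\begin{equation}\label{good}
\Psi(s)+2\iota\leq 2s\gamma .
\end{equation}
In particular $\gamma\geq0$, and $\gamma=0$ implies $\Psi(s)=0$.

\begin{lemma}[Reflection]\label{refl}
If $z$ forms an edge with each of the points $w=(w_1,\dots,w_s)$, then
$$T(w)+2I(z;w)\geq 2sJ-\Psi(s).$$
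\end{lemma}

\begin{proof}
Let $z'$ be a conditionally independent copy of $z$ given $w$. Using (\ref{chain}) in two orders we get
$$T(w)+2I(z;w)=T(z,z',w_1,\dots,w_s)\geq I(z;z')+\sum_{j=1}^s I(w_j;z,z').$$
Since $W$ is symmetric, $w_j$ is the centre of a fork with leaves $z,z'$. Hence $I(z;z')+sI(w_j;z,z')\geq 2sJ-\Psi(s)$. Averaging over $j$ completes the proof.
\end{proof}

\begin{definition}[Star]
A star with centre $z$ is a sequence of packets $\xi_1,\dots,\xi_n$ which are conditionally independent given the point $z$. A packet $\xi_i$ is either one point which forms an edge with $z$, or the pair of leaves of a fork with centre $z$, gain $\gamma_i\geq0$ and finite cost $\iota_i$. In the first case we put $\gamma_i=\iota_i=0$.
\end{definition}

\begin{corollary}\label{star}
If the packets of a star contain at most $s$ points in total, then
$$T(\xi_1,\dots,\xi_n)\leq\Psi(s)+\sum_i\iota_i.$$
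\end{corollary}

\begin{proof}
We may assume that the tuple $w$ of these points has length exactly $s$. Let $R=T(\xi_1,\dots,\xi_n)$. Then $T(w)=R+\sum\iota_i$, and conditional independence gives $R+I(z;w)=\sum I(z;\xi_i)=sJ-\sum\gamma_i$. Substituting into Lemma \ref{refl} we obtain $R\leq\Psi(s)+\sum\iota_i-2\sum\gamma_i$.
\end{proof}

\section{Resampling and Gluing}

Our plan is to give the vertices of $A$ a joint law in which every neighbourhood $N(b)$ looks like a part of one fixed star. The size of this star will depend only on local parameters of $H$. By (\ref{good}), the gain of a few good forks can then pay for the whole construction.

The law is built from conditionally independent couplings, as in \cite{Sz}. The idea of spreading a loss over many auxiliary vertices goes back to dependent random choice \cite{AKS}. Corollary \ref{transfer} below is an entropy counterpart of a theorem of Dragani\'c and Sudakov \cite{DS}, who embed graphs of maximum degree $\Delta$ with the help of an ordered clique on $4\Delta$ vertices.

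\begin{definition}[Resampling]
Let $\xi=(\xi_1,\dots,\xi_n)$ be a star and let $\sigma:V(\Gamma)\to\{1,\dots,n\}$ be a proper colouring of a graph $\Gamma$. Let $N^+(v)$ be the set of neighbours of $v$ whose colour is larger than $\sigma(v)$. Go through the vertices by decreasing colour, breaking ties in a fixed order. Given $\xi$ and all earlier choices, draw $X_v$ from the conditional law of $\xi_{\sigma(v)}$ given $(\xi_{<\sigma(v)},X_{N^+(v)})$. The price of $v$ is
$$c_v=I(\xi_{\sigma(v)};\xi_{<\sigma(v)},X_{N^+(v)}).$$
\end{definition}

By construction,
\begin{equation}\label{price}
I\bigl(X_v;\,\xi,(X_w)_{w\text{ before }v}\bigr)=c_v .
\end{equation}

\begin{lemma}\label{clique}
We have $T((X_v)_{v\in V(\Gamma)})\leq\sum_v c_v$. If $Q$ is a clique in $\Gamma$, then $(X_v)_{v\in Q}$ has the same law as $(\xi_{\sigma(v)})_{v\in Q}$.
\end{lemma}

\begin{proof}
The inequality follows from (\ref{chain}) and (\ref{price}). Let $v_1,v_2,\dots$ be the vertices of $Q$, with colours $i_1>i_2>\cdots$. We claim that $(X_{v_1},\dots,X_{v_j},\xi_{<i_j})$ has the same law as $(\xi_{i_1},\dots,\xi_{i_j},\xi_{<i_j})$. Since $v_1,\dots,v_{j-1}\in N^+(v_j)$, the law of the first tuple does not change when $X_{v_j}$ is replaced by $\xi_{i_j}$. Since $i_j<i_{j-1}$, the claim follows by induction on $j$.
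\end{proof}

A single colour may be expensive for a vertex, but the next lemma shows that most colours are cheap.

\begin{lemma}\label{onevertex}
Fix a proper colouring of $\Gamma-v$, with resampled packets $X_w$ and prices $c_w$. Let $L$ be an interval of colours with largest element $l$. Let $N'$ be the set of neighbours of $v$ with colour greater than $l$, and let $N''$ be the set of those with colour in $L$. For $i\in L$ not used on $N''$, let $c_v(i)$ be the price of $v$ when it receives the colour $i$. Then
$$\sum_i c_v(i)\leq T(\xi_1,\dots,\xi_l)+I(\xi_{\leq l};X_{N'})+\sum_{w\in N''}c_w .$$
Moreover $I(\xi_{\leq l};X_{N'})\leq\sum_{w\in N'}c_w$.
\end{lemma}

\begin{proof}
Adding $v$ with colour $i$ does not change the joint law of $\xi$ and the packets $X_w$ with $\sigma(w)>i$. For a neighbour $w$ of $v$, let $Z_w$ be the tuple of packets at the neighbours of $v$ which come before $w$. By the chain rule,
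$$c_v(i)=I(\xi_i;\xi_{<i})+I(\xi_i;X_{N'}\mid\xi_{<i})+\sum_{w\in N'',\ \sigma(w)>i}I(\xi_i;X_w\mid\xi_{<i},Z_w).$$
We sum over $i$ and use the chain rule again. The first two terms contribute at most $T(\xi_1,\dots,\xi_l)$ and $I(\xi_{\leq l};X_{N'})$. The terms containing a given $w$ contribute at most $I(\xi;X_w\mid Z_w)$, which is at most $c_w$ by (\ref{price}). The last statement follows in the same way from $I(\xi;X_{N'})=\sum_{w\in N'}I(\xi;X_w\mid Z_w)$.
\end{proof}

\begin{lemma}[Averaging]\label{average}
Let every vertex $v$ of $\Gamma$ have an interval $L_v$ of allowed colours and a number $0<m_v\leq|L_v|-\deg(v)$. Let $\beta_v,\alpha_{vw}\geq0$ satisfy $\sum_v\alpha_{vw}\leq\theta<1$ for every $w$. Assume that for every $v\in U\subseteq V(\Gamma)$ and every allowed proper colouring of $U-v$, the prices in the induced graph satisfy
$$\sum_i c_v(i)\leq m_v\Bigl(\beta_v+\sum_{w\in U-v}\alpha_{vw}c_w\Bigr),$$
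where $i$ runs over the colours in $L_v$ which properly extend the colouring. Then some allowed proper colouring of $\Gamma$ has $\sum_v c_v\leq(1-\theta)^{-1}\sum_v\beta_v$.
\end{lemma}

\begin{proof}
The non-negative vector $b=\sum_{j\geq0}\alpha^j\beta$ satisfies $b=\beta+\alpha b$ and $\sum b_v\leq(1-\theta)^{-1}\sum\beta_v$. Let $\mathbb{E}_U$ denote the average over all allowed proper colourings of the graph induced on $U$. We prove by induction on $|U|$ that $\mathbb{E}_U(c_v)\leq b_v$ for $v\in U$. There are at least $m_v$ times as many colourings of $U$ as of $U-v$. Thus
$$\mathbb{E}_U(c_v)\leq m_v^{-1}\,\mathbb{E}_{U-v}\Bigl(\sum_i c_v(i)\Bigr)\leq\beta_v+\sum_w\alpha_{vw}b_w=b_v .$$
The case $U=V(\Gamma)$ gives the lemma.
\end{proof}

\begin{corollary}\label{transfer}
Let $\Gamma$ have maximum degree at most $D$, and let each $L_v$ be an interval of $n>2D$ colours with largest element $l_v$. Then some allowed proper colouring has
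$$\sum_v c_v\leq\frac{1}{n-2D}\sum_v T(\xi_1,\dots,\xi_{l_v}).$$
\end{corollary}

\begin{proof}
By Lemma \ref{onevertex} we can apply Lemma \ref{average} with $m_v=n-D$, $\beta_v=T(\xi_1,\dots,\xi_{l_v})/(n-D)$ and $\theta=D/(n-D)$. Here $\alpha_{vw}=1/(n-D)$ for adjacent $v,w$, and $\alpha_{vw}=0$ otherwise.
\end{proof}

We now return to $H$. Partition $A$ into blocks of size one or two. Let $\Gamma$ be the graph on the blocks in which two different blocks are adjacent if some $b\in B$ has a neighbour in both. Write $q(v)$ for the codegree of a block $v$ of size two.

\begin{lemma}[Gluing]\label{glue}
Let $\xi$ be a star and let $\sigma$ be a proper colouring of $\Gamma$ such that $\xi_{\sigma(v)}$ has $|v|$ points for every block $v$. Then
$$\ln\tau(H)\geq\sum_{|v|=2}\bigl(q(v)\gamma_{\sigma(v)}-\iota_{\sigma(v)}\bigr)-\sum_v c_v+\delta(H).$$
\end{lemma}

\begin{proof}
Let $(x_a)_{a\in v}$ be the points of $X_v$. For $b\in B$, the blocks meeting $N(b)$ form a clique in $\Gamma$. By Lemma \ref{clique}, $x_{N(b)}$ has the same law as the corresponding tuple $w$ of points of the star. Given $x$, draw the points $y_b$ independently, each from the conditional law of the centre $z$ given $w=x_{N(b)}$. Then $y_b$ forms an edge with $x_a$ for every $a\in N(b)$. The parts of $w$ in different packets are conditionally independent given $z$, so
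$$I(y_b;x_{N(b)})=I(z;w)\leq\deg(b)J-\sum_{|v|=2,\ v\subseteq N(b)}\gamma_{\sigma(v)} .$$
Consequently the points $x_a,y_b$ together satisfy
$$T(x,y)\leq\sum_v c_v+\sum_{|v|=2}\iota_{\sigma(v)}+e(H)J-\sum_{|v|=2}q(v)\gamma_{\sigma(v)},$$
and Lemma \ref{jensen} applies.
\end{proof}

\medskip

\noindent{\it Proof of Theorem \ref{approx} (i).}~~Use blocks of size one and a star of $s$ single points, with all colours allowed. Corollaries \ref{star} and \ref{transfer} and Lemma \ref{glue} give
$$\ln\tau(H)\geq-|A|\,\Psi(s)/(s-2k).$$
The statement now follows from Lemma \ref{psi}.\qed

\medskip

\noindent{\bf Remark:}~Since $\Psi(s)\leq s\ln(1/d)$, letting $s\to\infty$ in the last inequality recovers the bound $\tau(H)\geq d^{|A|}$.

\medskip

\noindent{\it Proof of Theorem \ref{main}.}~~Let $M$ be a maximal family of disjoint pairs in $A$ with codegree greater than $72k$. Every uncovered vertex of $A$ is at distance two from a covered one, so $|A|\leq2(k+1)|M|\leq4k|M|$. As blocks we take the pairs in $M$ and the remaining single vertices. The maximum degree of $\Gamma$ is at most $2k$.

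Put $s=18k$ and fix an $s$-good fork with gain $\gamma$ and cost $\iota$. Take a star which consists of $6k$ single points followed by $6k$ pairs of leaves of this fork. It has $s$ points. Allow the first $6k$ colours for single vertices and the last $6k$ colours for pairs. By Corollaries \ref{star} and \ref{transfer} there is a colouring with
$$\sum_v c_v\leq\frac{|A|\Psi(s)+6k|M|\iota}{2k}\leq|M|\bigl(2\Psi(s)+3\iota\bigr).$$
By (\ref{good}) we have $2\Psi(s)+4\iota\leq4s\gamma=72k\gamma$. Lemma \ref{glue} therefore gives
$$\ln\tau(H)\geq\sum_{v\in M}(q(v)-72k)\gamma+\delta(H)\geq|M|\gamma+\delta(H)\geq0 .$$
If $\tau(H)=1$, then $\gamma=0$, and so $\Psi(s)=0$. Also $h=0$, because $H$ contains a four-cycle. By Lemma \ref{psi}, $W$ is constant.\qed

\section{Unbounded degrees}

In this section the blocks are the pairs of Theorem \ref{local}. A pair of small degree cannot afford the star which is needed by a neighbour of large degree. We therefore use a star with one part for each scale.

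Define the {\it level} $j(v)$ of a pair by $4k(v)\leq2^{j(v)}<8k(v)$. Its degree in $\Gamma$ is less than $2^{j(v)}/4$. For $j\geq0$ let $s_j=(j+1)2^{j+1}$ and fix an $s_j$-good fork. From now on $\gamma_j$ and $\iota_j$ denote the gain and the cost of this fork, and a pair of its leaves is said to have {\it type} $j$. Put $u_j=s_j\gamma_j$. By (\ref{good}) we have $\Psi(s_j)\leq2u_j$ and $\iota_j\leq u_j$. If $i<j$, then $s_i\leq s_j/2$ and so
$$s_j\gamma_i/2\leq s_j\gamma_i-\iota_i\leq\Psi(s_j)\leq2s_j\gamma_j .$$
Thus $\gamma_i\leq4\gamma_j$. Since $\sum_{i<j}s_i\leq s_j$, we get $\sum_{i\leq j}\iota_i\leq5u_j$.

Let $P_0$ consist of one pair of type $0$. Let $P_j$ consist of two copies of $P_{j-1}$ followed by $2^j$ pairs of type $j$, all packets being conditionally independent given a common centre. Our star is $P_n$, where $n$ is the largest level, and we regard each $P_j$ as an initial segment of it. There are $2^j$ pairs of each type $i\leq j$ in $P_j$. So $P_j$ has $s_j$ points, and the costs of its pairs add up to at most $5\cdot2^ju_j$. By Corollary \ref{star} its packets satisfy
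\begin{equation}\label{pj}
T(P_j)\leq7\cdot2^ju_j .
\end{equation}
A pair of level $j$ is allowed the last $2^j$ colours of the initial segment $P_j$. The copies in the construction serve to dilute the influence of the higher levels.

\begin{lemma}[Dilution]\label{dilute}
Fix an allowed proper colouring of an induced subgraph of $\Gamma$. If $N'$ is a set of its vertices, all of level greater than $j$, then
$$I(P_j;X_{N'})\leq2^j\Bigl(5u_j+\sum_{w\in N'}2^{-j(w)}\bigl(c_w+2u_{j(w)}\bigr)\Bigr).$$
\end{lemma}

\begin{proof}
We may assume that $N'$ is not empty. Let $l$ be its largest level and let $Y_i=(X_w: w\in N',\ j(w)\geq i)$. Put $S_j=P_j$. For $i>j$ let $S_i=(S_{i-1},S'_{i-1})$, where $S'_{i-1}$ is the counterpart of $S_{i-1}$ in the second copy of $P_{i-1}$ inside $P_i$. Then $S_i$ consists of $2^{i-j}$ copies of $P_j$.

Exchanging the two copies of $P_{i-1}$ inside $P_i$ preserves the law of the star. It also preserves the joint law of the star and all $X_w$ with $j(w)\geq i$. This follows by induction along the resampling order: the colour of such a $w$ lies beyond both copies, so the conditional law used to draw $X_w$ is almost surely unchanged by the exchange. Hence $I(Y_i;S_{i-1})=I(Y_i;S'_{i-1})$. We also have $I(Y_i;S'_{i-1})\leq I(S_{i-1};S'_{i-1})+I(Y_i;S'_{i-1}\mid S_{i-1})$. Together with (\ref{price}) this gives
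\begin{align*}
2I(Y_i;S_{i-1})&\leq I(Y_i;S_i)+I(S_{i-1};S'_{i-1})\\
&\leq I(Y_{i+1};S_i)+\sum_{w\in N',\ j(w)=i}c_w+T(S_i)-2T(S_{i-1}),
\end{align*}
where $T$ is taken between packets. Multiply by $2^{j-i}$ and sum over $j<i\leq l$. As $Y_{l+1}$ is empty, the sum telescopes to
$$I(X_{N'};P_j)\leq\sum_{w\in N'}2^{j-j(w)}c_w+2^{j-l}T(S_l).$$
Finally $T(S_l)\leq2u_l+5\cdot2^lu_j$ by Corollary \ref{star}, and $l=j(w)$ for some $w\in N'$.
\end{proof}

\medskip

\noindent{\it Proof of Theorem \ref{local}.}~~Let $v$ have level $j$. In Lemma \ref{onevertex}, the set $N'$ consists of the neighbours of higher level and $N''$ of the neighbours of level $j$. By (\ref{pj}) and Lemma \ref{dilute}, in every induced subgraph containing $v$ we have
$$\sum_i c_v(i)\leq2^j\Bigl(12u_j+\sum_{w\sim v}2^{-j(w)}\bigl(c_w+2u_{j(w)}\bigr)\Bigr).$$
So Lemma \ref{average} applies with
$$m_v=2^{j(v)-1},\qquad\beta_v=24u_{j(v)}+4\sum_{w\sim v}2^{-j(w)}u_{j(w)},$$
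and with $\alpha_{vw}=2^{1-j(w)}$ for $w\sim v$ and $\alpha_{vw}=0$ otherwise. Each $w$ has fewer than $2^{j(w)}/4$ neighbours. Hence we can take $\theta=1/2$, and $\sum\beta_v\leq25\sum u_{j(v)}$. We obtain a colouring with $\sum c_v\leq50\sum u_{j(v)}$, and Lemma \ref{glue} gives
$$\ln\tau(H)\geq\sum_v\bigl(q(v)-51s_{j(v)}\bigr)\gamma_{j(v)}+\delta(H).$$
Since $s_{j(v)}<16k(v)\log_2(16k(v))$, every coefficient $q(v)-51s_{j(v)}$ is positive. Thus $\tau(H)\geq1$. In the case of equality $h=0$ and $\Psi(s_{j(v)})=0$, so $W$ is constant by Lemma \ref{psi}.\qed

\medskip

\noindent{\it Proof of Corollary \ref{twoside}.}~~Let $H'$ be obtained by taking two copies of each vertex of $A$ and $m$ copies of each vertex of $B$. The two copies of $a$ form a pair $v$ with codegree $m\deg(a)$ and with $k(v)\leq r\deg(a)\leq r\Delta$. So Theorem \ref{local} applies to $H'$. Fix the variables $y$ belonging to the copies of $B$, and let $f(y)$ be the integral of the edge factors at one copy of $A$ over the variables of that copy. Then $t(H',W)=\int f^2$ and $t(H[m],W)=\int f^m$. Jensen's inequality gives $\tau(H[m])\geq\tau(H')^{m/2}$, which proves both assertions.\qed

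\section{Graphs without four-cycles}

If $H$ has no four-cycle, then an approximate inequality can be obtained from forks alone, by resampling the two classes of $H$ one after the other.

\medskip

\noindent{\it Proof of Theorem \ref{approx} (ii).}~~Take a star of single points $w=(w_a)_{a\in A}$ with centre $z$. Given the star, draw the points $y_b$ independently, each from the conditional law of $z$ given $w_{N(b)}$. Put $Y_a=y_{N(a)}$. Given $y$, draw the points $x_a$ independently, each from the conditional law of $w_a$ given $Y_a$. Then $x_a$ and $y_b$ form an edge whenever $ab\in E(H)$, and $T(x,y)=T(y)+\sum_aI(w_a;Y_a)$. We have
$$T(y)+I(z,w;y)=\sum_bI(y_b;w_{N(b)})\leq e(H)J .$$
The points $w_a$ are conditionally independent given $z$, so $I(z,w;y)\geq\sum_aI(w_a;Y_a\mid z)$. By Lemma \ref{jensen},
\begin{equation}\label{diff}
\ln\tau(H)\geq\sum_{a\in A}\bigl(I(w_a;Y_a\mid z)-I(w_a;Y_a)\bigr).
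\end{equation}

Let $b$ have degree $n$. For $a\in N(b)$, the fork with centre $w_a$ and leaves $z,y_b$ has a gain $\gamma$ and a cost $\iota$ which do not depend on $a$. From
$$\iota+n(2J-\gamma)\leq T\bigl(z,y_b,(w_a)_{a\in N(b)}\bigr)=nJ+I(y_b;w_{N(b)})\leq2nJ$$
we get $\iota\leq n\gamma$. Therefore
\begin{equation}\label{partner}
I(y_b;z\mid w_a)=\iota-\gamma\leq\iota\leq2n\gamma-\iota\leq\Psi(2\Delta).
\end{equation}

Now let $a$ have degree $n$, and put $Q=\sum_{b\in N(a)}I(y_b;z\mid w_a)$. As $H$ has no four-cycle, the sets $N(b)-a$ with $b\in N(a)$ are disjoint. So the points of $Y_a$ are conditionally independent given $(w_a,z)$, and
$$T\bigl(w_a,z,(y_b)_{b\in N(a)}\bigr)=(n+1)J+Q .$$
Removing $z$ decreases the left side by at least $J$, so $I(w_a;Y_a)\leq nJ+Q$. The left side is also equal to $T(z,(y_b)_{b\in N(a)})+I(w_a;z,Y_a)$. Lemma \ref{refl} with centre $w_a$ thus gives $I(w_a;z,Y_a)\geq(n+1)J-Q-\Psi(n+1)$, that is,
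$$I(w_a;Y_a\mid z)\geq nJ-Q-\Psi(n+1).$$
By (\ref{partner}) we have $Q\leq n\Psi(2\Delta)$. Hence the term of $a$ in (\ref{diff}) is at least $-(2n+1)\Psi(2\Delta)\geq-3n\Psi(2\Delta)$. Summing over $a$ and using Lemma \ref{psi} completes the proof.\qed

\end{document}
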